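\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}

\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\nto}{\nrightarrow}

\begin{document}

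\title{Sharp Thresholds for Asymmetric Ramsey Properties of Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $G\to(H_1,\dots,H_s)$ if every $s$-colouring of $E(G)$ contains, for some $i$, a copy of $H_i$ in colour $i$. When at least two of the $H_i$ contain a cycle, the Kohayakawa--Kreuter conjecture, now a theorem, locates the threshold for this property in $G(n,p)$ up to a constant factor. We prove that this threshold is sharp if the two largest $2$-densities are equal, and also if the densest graph satisfies a weak balancedness condition. This covers every tuple of cliques and cycles. In the symmetric case it gives a sharp threshold for every graph containing a cycle and any number of colours, as predicted by Friedgut, R\"odl, Ruci\'nski and Tetali.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bH=(H_1,\dots,H_s)$ be a tuple of $s\ge2$ graphs, each with at least one edge. A colouring $E(G)\to[s]$ is \emph{good} if no $H_i$ has a copy all of whose edges receive colour $i$. We write $G\nto\bH$ if $G$ has a good colouring. Otherwise $G$ is \emph{Ramsey} for $\bH$, and we write $G\to\bH$.

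For the symmetric case, where every $H_i$ is the same graph $H$ and $H$ contains a cycle, R\"odl and Ruci\'nski~\cite{RR} proved that $G(n,p)$ becomes Ramsey when $p$ has order $n^{-1/m_2(H)}$. Here
\[
m_2(H):=\max\left(\left\{\frac{e(J)-1}{v(J)-2}: J\se H,\ v(J)\ge3\right\}\cup\left\{\frac12\right\}\right)
\]
is the \emph{$2$-density} of $H$. For a general tuple satisfying
\begin{equation}\label{eq:order}
m_2(H_1)\ge\dots\ge m_2(H_s)\qquad\text{and}\qquad m_2(H_2)>1,
\end{equation}
Kohayakawa and Kreuter~\cite{KK} conjectured that the role of $m_2(H)$ is played by
\[
m_2(H_1,H_2):=\max\left\{\frac{e(J)}{v(J)-2+1/m_2(H_2)}:J\se H_1,\ e(J)\ge1\right\}.
\]
That is, there should be constants $c_0,c_1>0$ such that
\begin{equation}\label{eq:KK}
\lim_{n\to\infty}\Pr\big(G(n,p)\to\bH\big)=
\begin{cases}
0&\text{if }p\le c_0n^{-1/m_2(H_1,H_2)},\\
1&\text{if }p\ge c_1n^{-1/m_2(H_1,H_2)}.
\end{cases}
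\end{equation}
The $1$-statement is due to Mousset, Nenadov and Samotij~\cite{MNS}. The $0$-statement was obtained for cycles in~\cite{KK}, for cliques by Marciniszyn, Skokan, Sp\"ohel and Steger~\cite{MSSS}, and for the pairs $(K_r,C_\ell)$ by Liebenau, Mattos, Mendon\c{c}a and Skokan~\cite{LMMS}. Kuperwasser and Samotij~\cite{KS} settled the case $m_2(H_1)=m_2(H_2)$. Bowtell, Hancock and Hyde~\cite{BHH} and Kuperwasser, Samotij and Wigderson~\cite{KSW} reduced the rest to a deterministic problem, which was solved by Christoph, Martinsson, Steiner and Wigderson~\cite{CMSW}. Thus~\eqref{eq:KK} is now known for all tuples satisfying~\eqref{eq:order}.

These results leave a constant factor between the two statements. The threshold is called \emph{sharp} if this factor can be reduced to $1+o(1)$. Friedgut, R\"odl, Ruci\'nski and Tetali~\cite{FRRT} proved sharpness for $(K_3,K_3)$, and suggested that it holds for $(H,\dots,H)$ whenever $H$ contains a cycle. Schacht and Schulenburg~\cite{SS} confirmed this for two colours and strictly $2$-balanced, nearly bipartite $H$. The strongest result we know of is that of Friedgut, Kuperwasser, Samotij and Schacht~\cite{FKSS}. It allows any number of colours, and requires $H$ to be strictly $2$-balanced and to satisfy a homomorphism condition called collapsibility, which fails for the Petersen graph. Sharp thresholds were also found recently for asymmetric vertex-Ramsey properties~\cite{HHK} and for Ramsey multiplicity~\cite{LLS}. We are not aware of an earlier sharp threshold result for asymmetric edge colourings in the setting of~\eqref{eq:order}.

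Our main theorem closes the gap in~\eqref{eq:KK} for all symmetric tuples and for a wide class of asymmetric ones.

\begin{theorem}\label{thm:main}
Let $\bH$ satisfy~\eqref{eq:order} and one of the following conditions:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $m_2(H_1)=m_2(H_2)$;
\item every edge of $H_1$ lies in some $J\se H_1$ with $v(J)\ge 3$ and $\frac{e(J)-1}{v(J)-2}>m_2(H_1,H_2)$.
\end{enumerate}
Then there is a function $c(n)$, bounded between two positive constants, such that for every $\eps>0$,
\[
\lim_{n\to\infty}\Pr\big(G(n,p)\to\bH\big)=
\begin{cases}
0&\text{if }p\le(1-\eps)\,c(n)\,n^{-1/m_2(H_1,H_2)},\\
1&\text{if }p\ge(1+\eps)\,c(n)\,n^{-1/m_2(H_1,H_2)}.
\end{cases}
\]
\end{theorem}

No balancedness is required of $H_2,\dots,H_s$, nor of $H_1$ in case (i). If $m_2(H_1)>m_2(H_2)$, then $m_2(H_1)>m_2(H_1,H_2)>m_2(H_2)$; see~\cite{KSW}. It follows that (i) or (ii) holds whenever $J=H_1$ attains the maximum defining either $m_2(H_1)$ or $m_2(H_1,H_2)$. In particular, the $0$-statement of~\cite{LMMS} extends to within a factor $1+o(1)$ of the $1$-statement.

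\begin{corollary}
The property $G(n,p)\to(K_r,C_\ell)$ has a sharp threshold for all $r,\ell\ge3$. The same holds for every tuple of cliques and cycles with at least three vertices each.
\end{corollary}

Case (i) confirms the prediction of~\cite{FRRT} in full. Some assumption on $H$ is needed here, since the threshold for stars is not sharp~\cite{FK}.

\begin{corollary}
If $H$ contains a cycle, then $G(n,p)\to(H,\dots,H)$ has a sharp threshold for every number $s\ge2$ of colours.
\end{corollary}

Two questions are left open. We do not treat tuples for which both (i) and (ii) fail, such as a large clique with a pendant edge paired with a cycle. Also, as in all the earlier work, we do not show that $c(n)$ converges; this is open even for $(K_3,K_3)$, see~\cite[Problem~2.4]{Conlon}.

Like~\cite{FHPS,SS,FKSS}, we combine Friedgut's criterion~\cite{Friedgut} with hypergraph containers~\cite{BMS,ST}. The criterion says that if the threshold is not sharp, then adding one copy of some fixed graph $B$ often makes $G(n,p)$ Ramsey. We add two steps. First, Harris's inequality yields many large vertex sets in which \emph{every} copy of $B$ has this effect. Ramsey's theorem can be applied inside these sets, and this replaces collapsibility. Second, we apply containers to the two colour classes of a colouring of $B$, and not to the graphs $H_i$. Together with a sampling argument that makes the number of containers very small, this replaces strict balancedness. Lists of colours were already used in~\cite{FKSS}, and the way we combine containers with Ramsey's theorem goes back to Nenadov and Steger~\cite{NS}.

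Section~\ref{sec:tech} deduces Theorem~\ref{thm:main} from a technical theorem and a boosting lemma. Section~\ref{sec:proof} reduces the technical theorem to five lemmas. The boosting lemma is proved in Section~\ref{sec:boost}, the two container lemmas in Section~\ref{sec:cont}, and the two probabilistic lemmas in Section~\ref{sec:prob}. The appendix contains the proof of the remaining lemma, which concerns graph decompositions.

\section{The main technical result}\label{sec:tech}

From now on we fix a tuple $\bH$ as in Theorem~\ref{thm:main}. We may assume that no $H_i$ has isolated vertices. Set
\[
m=m_2(H_1,H_2),\qquad \mu=m_2(H_2),\qquad M=n^{2-1/\mu},\qquad \lambda(J)=v(J)-\frac{e(J)}{m}.
\]
We have $1<\mu\le m\le m_2(H_1)$. Hence $n=o(M)$, and $m=\mu$ in case (i). Moreover,
\begin{equation}\label{eq:lambda}
\lambda(J)\ge2-1/\mu\qquad\text{for all $i\in[s]$ and all $J\se H_i$ with $e(J)\ge1$.}
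\end{equation}
For $i=1$ this is the definition of $m$. For $i\ge2$ it follows from $e(J)\le\mu(v(J)-2)+1$ and $m\ge\mu$. As usual, $m(B)$ is the maximum of $e(J)/v(J)$ over all $J\se B$, and a.a.s.\ means with probability tending to $1$. Graphs on $[n]$ are identified with their edge sets.

Let $B$ be a graph on the vertex set $[k]$ with at least one edge. By a \emph{tuple} $t$ we mean an injection $t\colon[k]\to[n]$. For $F\se B$, we write $F(t)$ for the image of $E(F)$ under $t$. Given a graph $G$ on $[n]$, define
\[
A_B(G)=\{t: G\cup B(t)\to\bH\}.
\]
A set $X\se[n]$ is \emph{boosting} for $G$ if every tuple with image in $X$ belongs to $A_B(G)$. Our technical result says that if a typical graph has many boosting sets, then a few more random edges make it Ramsey.

\begin{theorem}\label{thm:tech}
For every $B$ with $m(B)\le m$ there is an integer $K\ge v(B)$ with the following property. Let $\delta,\eps>0$ and $p=\Theta(n^{-1/m})$, and let $G\sim G(n,p)$ and $\Gamma\sim G(n,\eps p)$ be independent. Then
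\[
\Pr\big(G\text{ has at least $\delta n^K$ boosting $K$-sets and }G\cup\Gamma\nto\bH\big)=o(1).
\]
\end{theorem}

The next lemma supplies boosting sets when the threshold is not sharp. Write $f_n(p)=\Pr(G(n,p)\to\bH)$.

\begin{lemma}\label{lem:boost}
Let $\xi>0$ and $q=\Theta(n^{-1/m})$, and suppose that
\[
\xi\le f_n(q)\le f_n((1+\xi)q)\le1-\xi
\]
for infinitely many $n$. Then there are a graph $B$ with $m(B)\le m$ and a function $p=\Theta(n^{-1/m})$ such that the following hold along an infinite sequence of values of $n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $f_n((1+\eps)p)\le f_n(p)+4\eps/\xi$ for all $0<\eps\le1$.
\item For every $K\ge v(B)$ there is $0<\delta<1$ such that, for large $n$ and $G\sim G(n,p)$,
\[
\Pr\big(G\text{ has at least $\delta n^K$ boosting $K$-sets and }G\nto\bH\big)\ge\delta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
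For large $n$, define $\hat p=c(n)n^{-1/m}$ by $f_n(\hat p)=1/2$. By~\eqref{eq:KK}, we have $c_0\le c(n)\le c_1$. Suppose that the conclusion fails for some $\eps_0\in(0,1)$. Since $f_n$ is increasing, the hypothesis of Lemma~\ref{lem:boost} then holds for some $\xi>0$, with $q=(1-\eps_0)\hat p$ or $q=\hat p$.

Take $B$ and $p$ from that lemma, then $K$ from Theorem~\ref{thm:tech}, and then $\delta$ from Lemma~\ref{lem:boost}(b). Put $\eps=\delta\xi/8$, and let $G$ and $\Gamma$ be as in Theorem~\ref{thm:tech}. Their union is a binomial random graph of density at most $(1+\eps)p$. Therefore, along the sequence given by the lemma,
\[
\delta/2\ge f_n((1+\eps)p)-f_n(p)\ge\Pr\big(G\nto\bH\text{ and }G\cup\Gamma\to\bH\big)\ge\delta-o(1),
\]
a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:proof}

We first list the five lemmas on which the proof rests. The first one provides the colourings of $B$ that we use.

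\begin{lemma}\label{lem:decomp}
Let $m>1$ and $m(B)\le m$. Then $B$ can be split into two edge-disjoint spanning subgraphs $B_1$ and $B_2$ in each of the following ways:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $m_2(B_1)<m$ and $m_2(B_2)<m$;
\item $m_2(B_1)\le m$ and $B_2$ is a forest.
\end{enumerate}
\end{lemma}

Let $F$ be a graph on $[k]$ and let $U$ be a set of tuples. A graph on $[n]$ is \emph{$(F,U)$-free} if it contains $F(t)$ for no $t\in U$. The following is a routine consequence of the container method.

\begin{lemma}\label{lem:sparse}
Let $F$ be a graph on $[k]$ with $m_2(F)<\mu$, and let $\gamma>0$. For every set $U$ of tuples there is a family $\cC$ of graphs on $[n]$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item every $(F,U)$-free graph is contained in a member of $\cC$;
\item each $C\in\cC$ contains $F(t)$ for at most $\gamma n^k$ tuples $t\in U$;
\item $|\cC|\le e^{o(M)}$, uniformly in $U$.
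\end{enumerate}
\end{lemma}

In case (i) we shall apply Lemma~\ref{lem:sparse} once for each colouring of $G$, which gives $e^{O(M)}$ containers in total. This is too many for a union bound. The next lemma replaces them by $2^{O(n)}$ graphs, at the cost of a few uncovered pairs. For a set $A$ of tuples and a sequence $\bC=(C_f)_{f\in E(B)}$ of graphs on $[n]$, put
\[
\Lambda_A(\bC)=n^{-k}\,\big|\{t\in A: t(f)\in C_f\text{ for all }f\in E(B)\}\big|.
\]

\begin{lemma}\label{lem:dense}
For every graph $B$ on $[k]$ and every $\eta\in(0,1)$ there are $\gamma,L>0$ such that, for every $n$ and every set $A$ of tuples, some family $\cR$ of at most $2^{Ln}$ graphs on $[n]$ has the following property. Whenever $\Lambda_A(\bC)\le\gamma$, there are graphs $R_f\in\cR$ with
\[
\Lambda_A\big((R_f)_{f\in E(B)}\big)\le\eta\qquad\text{and}\qquad|C_f\sm R_f|\le\eta n^2\ \text{ for all }f\in E(B).
\]
\end{lemma}

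The last two lemmas concern random graphs. The second of them is the only place where condition (ii) enters.

\begin{lemma}\label{lem:janson}
Let $h\ge\max_iv(H_i)$, $\beta>0$ and $p'=\Theta(n^{-1/m})$. There is $\kappa>0$ such that the following holds for large $n$. If a graph $Q$ on $[n]$ has at least $\beta n^h$ copies of $K_h$ and $i\in[s]$, then with probability at least $1-e^{-\kappa M}$ the graph $Q\cap G(n,p')$ contains $H_i$ even after the deletion of any set of at most $\kappa M$ edges.
\end{lemma}

\begin{lemma}\label{lem:clean}
Assume condition \textup{(ii)}. Let $F$ be a graph on $[k]$ with $m_2(F)\le m$, and let $G\sim G(n,p)$ with $p=\Theta(n^{-1/m})$. Then a.a.s.\ there are only $o(n^k)$ tuples $t$ for which some copy of $H_1$ in $G\cup F(t)$ uses an edge of $F(t)$.
\end{lemma}

Now fix $B$, $\delta$, $\eps$ and $p$ as in Theorem~\ref{thm:tech}, with $V(B)=[k]$. Put
\[
h=\max\{k,v(H_1),\dots,v(H_s)\}\qquad\text{and}\qquad\beta=2^{-s}\delta.
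\]
By Ramsey's theorem there is $K\ge h$, depending only on $h$ and $s$, such that every colouring of the pairs of a $K$-set with $2^s$ colours has a monochromatic $h$-set. We use boosting sets only through the following observation.

\begin{obs}\label{obs:ramsey}
Suppose that $G$ has at least $\delta n^K$ boosting $K$-sets and that each pair in $[n]$ is given a list, which is a subset of $[s]$. Then there is $S\se[s]$ such that the graph of all pairs with list $S$ has at least $\beta n^h$ copies of $K_h$, and contains $B(t)$ for at least $\beta n^k$ tuples $t\in A_B(G)$.
\end{obs}

\begin{proof}
Each boosting $K$-set has an $h$-subset whose pairs all have the same list, and this subset is boosting too. An $h$-set lies in at most $n^{K-h}$ sets of size $K$. So for some $S$ there are at least $\beta n^h$ boosting $h$-sets all of whose pairs have list $S$. A tuple lies inside at most $n^{h-k}$ of these sets, which gives the second assertion.
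\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
In each of the two cases we fix a graph $G$ that has at least $\delta n^K$ boosting $K$-sets and one further property which holds a.a.s. We then show that $G\cup\Gamma\to\bH$ with probability $1-o(1)$, uniformly in $G$. Write $A=A_B(G)$. We begin with the simpler case.

\medskip
\noindent\emph{Condition \textup{(ii)} holds.}
Split $B$ as in Lemma~\ref{lem:decomp}(b). Let $U$ be the set of all $t\in A$ such that no copy of $H_1$ in $G\cup B_1(t)$ uses an edge of $B_1(t)$. By Lemma~\ref{lem:clean}, we may assume that $|A\sm U|\le\beta n^k/3$. As $m_2(B_2)\le1<\mu$, Lemma~\ref{lem:sparse} applies to $B_2$ and $U$ with $\gamma=\beta/3$, and gives a family $\cC$.

Let $\cQ$ consist of those graphs $K_n\sm(C_2\cup\dots\cup C_s)$, with $C_2,\dots,C_s\in\cC$, that have at least $\beta n^h$ copies of $K_h$. Since $|\cQ|\le e^{o(M)}$, Lemma~\ref{lem:janson} and a union bound show that a.a.s.\ $\Gamma\cap Q$ contains $H_1$ for every $Q\in\cQ$. Assume that this event holds, and suppose that $G\cup\Gamma$ has a good colouring, with colour classes $E_1,\dots,E_s$.

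We claim that $E_j$ is $(B_2,U)$-free for each $j\ge2$. Suppose that $B_2(t)\se E_j$ for some $t\in U$. Keep the colours on $G\cup B_2(t)$ and give colour $1$ to the remaining edges of $B(t)$. A forbidden monochromatic graph in this colouring would be a copy of $H_1$ inside $G\cup B_1(t)$ that uses an edge of $B_1(t)$. There is no such copy, so $G\cup B(t)\nto\bH$. This contradicts $t\in A$ and proves the claim.

Hence there are $C_2,\dots,C_s\in\cC$ with $E_j\se C_j$. Give each pair $xy$ the list $\{j\ge2:xy\in C_j\}$, and take $S$ from Observation~\ref{obs:ramsey}. Each $C_j$ contains $B_2(t)$ for at most $2\beta n^k/3$ tuples $t\in A$, so $S=\emptyset$. Thus $Q=K_n\sm(C_2\cup\dots\cup C_s)$ belongs to $\cQ$. But $\Gamma\cap Q\se E_1$, so $E_1$ contains $H_1$, a contradiction.

\medskip
\noindent\emph{Condition \textup{(i)} holds.}
Now $m=\mu$, so $n^2p\le DM$ for some constant $D\ge1$, and we may assume that $e(G)\le DM$. Split $B$ as in Lemma~\ref{lem:decomp}(a). Take $\kappa$ from Lemma~\ref{lem:janson} with $p'=\eps p$, put $b=s^2e(B)$, and choose $0<\eta<\min\{\beta,1\}$ so small that
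\begin{equation}\label{eq:eta}
\left(\frac{3sb\eta\eps D}{\kappa}\right)^{\kappa/s}\le s^{-2D}.
\end{equation}
Let $\gamma$ and $\cR$ be given by Lemma~\ref{lem:dense} for $B$, $\eta$ and $A$.

For each colouring $\varphi\colon E(G)\to[s]$, each $i\in[s]$ and each $a\in\{1,2\}$, set
\[
U(\varphi,i,a)=\{t:\varphi^{-1}(i)\cup B_a(t)\text{ contains a copy of }H_i\}.
\]
Let $\cC(\varphi,i,a)$ be the family given by Lemma~\ref{lem:sparse} for $B_a$, $U(\varphi,i,a)$ and $\gamma/2$. We define four families, none of which depends on $\Gamma$:
\begin{itemize}
\item $\cC^*$ consists of all $C'\cap C''$ with $C'\in\cC(\varphi,i,1)$ and $C''\in\cC(\varphi,i,2)$ for some $\varphi$ and $i$;
\item $\cR^*$ consists of all intersections of at most $b$ members of $\cR$;
\item $\cY$ consists of those $C\sm R$, with $C\in\cC^*$ and $R\in\cR^*$, that have at most $b\eta n^2$ edges;
\item $\cQ$ consists of those complements of unions of $s-1$ members of $\cR^*$ that have at least $\beta n^h$ copies of $K_h$.
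\end{itemize}
There are at most $s^{DM}$ colourings $\varphi$, and $n=o(M)$. Hence $|\cY|\le s^{DM}e^{o(M)}$ and $|\cQ|\le e^{o(M)}$.

For $Y\in\cY$, the variable $Z=|\Gamma\cap Y|$ is binomial with mean at most $b\eta\eps DM$. By the tail bound $\Pr(Z\ge x)\le(3\,\Ex Z/x)^x$ and~\eqref{eq:eta}, we have $\Pr(Z\ge\kappa M/s)\le s^{-2DM}$. Together with Lemma~\ref{lem:janson}, this shows that a.a.s.\ both of the following hold:
\begin{enumerate}[label=(P\arabic*)]
\item $|\Gamma\cap Y|<\kappa M/s$ for all $Y\in\cY$;
\item for all $Q\in\cQ$ and $i\in[s]$, the graph $\Gamma\cap Q$ contains $H_i$ even after the deletion of any set of at most $\kappa M$ edges.
\end{enumerate}

Assume (P1) and (P2), and suppose that $G\cup\Gamma$ has a good colouring, with colour classes $E_1,\dots,E_s$. Let $\varphi$ be its restriction to $G$. The graph $E_i$ contains $\varphi^{-1}(i)$ and has no copy of $H_i$, so it is $(B_a,U(\varphi,i,a))$-free for $a=1,2$. Thus $E_i\se C_i$, where $C_i\in\cC^*$ is the intersection of a member of $\cC(\varphi,i,1)$ and a member of $\cC(\varphi,i,2)$.

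Let $i\ne j$. We have
\[
A\se U(\varphi,i,1)\cup U(\varphi,j,2).
\]
Indeed, for $t$ outside this union we can extend $\varphi$ to a good colouring of $G\cup B(t)$, by giving colour $i$ to the new edges of $B_1(t)$ and colour $j$ to the new edges of $B_2(t)$. Consequently, the sequence $\bC$ that assigns $C_i$ to the edges of $B_1$ and $C_j$ to the edges of $B_2$ satisfies $\Lambda_A(\bC)\le\gamma$.

Apply Lemma~\ref{lem:dense} to this sequence, for every ordered pair $i\ne j$. For each colour $i$, let $R_i\in\cR^*$ be the intersection of all the graphs that replace $C_i$ in these applications. Then $C_i\sm R_i\in\cY$, and
\begin{equation}\label{eq:few}
\big|\{t\in A:B_1(t)\se R_i\text{ and }B_2(t)\se R_j\}\big|\le\eta n^k<\beta n^k\qquad\text{for all }i\ne j.
\end{equation}
Give each pair $xy$ the list $\{i:xy\in R_i\}$, and take $S$ from Observation~\ref{obs:ramsey}. By~\eqref{eq:few}, we have $S\se\{i\}$ for some $i$. So $Q=K_n\sm\bigcup_{j\ne i}R_j$ belongs to $\cQ$. An edge of $\Gamma\cap Q$ with colour $j\ne i$ lies in $C_j\sm R_j$, and by (P1) there are fewer than $\kappa M$ such edges altogether. By (P2), the class $E_i$ contains $H_i$. This contradiction completes the proof.
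\end{proof}

\section{The boosting lemma}\label{sec:boost}

This section is devoted to Lemma~\ref{lem:boost}. A graph $B$ is \emph{balanced} if $m(B)=e(B)/v(B)$. We use Friedgut's theorem in its original form.

\begin{theorem}[Friedgut {\cite[Theorem~1.1]{Friedgut}}]\label{thm:friedgut}
For all $C,\nu>0$ there is $k_0$ such that the following holds. Let $\cP$ be an increasing, isomorphism-invariant property of graphs on $[n]$, and suppose that $p\cdot\frac{d}{dp}\Pr(G(n,p)\in\cP)\le C$. Then there is a family $\cB$ of balanced graphs, each with at most $k_0$ edges, such that the property $\cS$ of containing a member of $\cB$ satisfies $\Pr(G(n,p)\in\cP\triangle\cS)\le\nu$.
\end{theorem}

We also use Harris's inequality, by which increasing functions on a product space are non-negatively correlated. Finally, the Margulis--Russo formula says that $f_n'(p)$ is the expected number of \emph{pivotal} pairs, that is, of pairs whose status decides whether $G(n,p)$ is Ramsey.

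\begin{proof}[Proof of Lemma~\ref{lem:boost}]
Note that $\xi\le1/2$. Choose $x\in[0,\xi]$ to maximise $f_n((1+x)q)-2x/\xi$, and put $p=(1+x)q$. Comparison with the value at $0$ gives $x\le\xi/2$. If $\eps\le\xi/4$, then $x+\eps(1+x)\le\xi$, so the choice of $x$ yields
\[
f_n((1+\eps)p)-f_n(p)\le2\eps(1+x)/\xi\le4\eps/\xi.
\]
For larger $\eps$ the final bound is trivial. This proves (a), and also shows that $pf_n'(p)\le4/\xi$. Moreover, $\xi\le f_n(p)\le1-\xi$.

Next we find $B$. Let $G\sim G(n,p)$, and let $\cP$ be the event $G\to\bH$. Apply Theorem~\ref{thm:friedgut} with $\nu=\xi^2/4$, and pass to a subsequence on which the finite family $\cB$ does not depend on $n$. Then
\[
\Cov(\one_\cP,\one_\cS)\ge\operatorname{Var}(\one_\cP)-\nu\ge\xi^2/2\qquad\text{and}\qquad\Pr(\cS)\le1-\xi/2.
\]
A balanced graph $F$ with $\lambda(F)>0$ a.a.s.\ appears in $G$ (see~\cite[Theorem~3.4]{JLR}). So every $F\in\cB$ has an edge and satisfies $\lambda(F)\le0$. The number $N_F$ of labelled copies of $F$ in $G$ therefore has $\Ex N_F=\Theta(n^{\lambda(F)})=O(1)$.

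Put $N=\sum_{F\in\cB}N_F$. The function $N-\one_\cS=\max\{N-1,0\}$ is increasing, so Harris's inequality gives $\Cov(\one_\cP,N)\ge\xi^2/2$. On a further subsequence there is thus a fixed $B\in\cB$, say on the vertex set $[k]$, such that for every tuple $t$,
\[
\frac{\xi^2}{2|\cB|}\le\Cov(\one_\cP,N_B)=\Ex N_B\cdot\Big(\Pr\big(G\cup B(t)\to\bH\big)-\Pr(\cP)\Big).
\]
It follows that $\Ex N_B=\Theta(1)$, so $\lambda(B)=0$ and $m(B)=m$. It also follows that there is a constant $\theta>0$ with
\begin{equation}\label{eq:boost}
\Pr\big(G\cup B(t)\to\bH\big)-\Pr(\cP)\ge2\theta.
\end{equation}

To prove (b), fix $K\ge k$ and a $K$-set $X\se[n]$. Let $G-X$ be the subgraph induced by $[n]\sm X$. For a tuple $t$ with image in $X$, define
\[
\rho=\Pr(\cP\mid G-X)\qquad\text{and}\qquad\sigma=\Pr\big(G\cup B(t)\to\bH\mid G-X\big).
\]
Permutations of $X$ fix $G-X$, so $\sigma$ does not depend on $t$. Given $G-X$, each event $G\cup B(t)\to\bH$ is increasing in the pairs that meet $X$. By Harris's inequality,
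\begin{equation}\label{eq:harris}
\Pr(X\text{ is boosting}\mid G-X)\ge\sigma^{K^k}.
\end{equation}

\begin{claim}\label{cl:rho}
$\Ex[\rho(1-\rho)]=O(1/n)$.
\end{claim}

\begin{proof}
If we resample all pairs that meet $X$, then $\one_\cP$ changes with probability $2\,\Ex[\rho(1-\rho)]$. Resample these pairs one at a time. There are at most $Kn$ steps, and each intermediate graph is distributed as $G(n,p)$. By symmetry and the Margulis--Russo formula, a given pair is pivotal with probability $f_n'(p)/\binom n2$. So each step changes $\one_\cP$ with probability at most $2pf_n'(p)/\binom n2=O(n^{-2})$.
\end{proof}

By~\eqref{eq:boost}, we have $\Ex[\sigma-\rho]\ge2\theta$, so the event $\cE=\{\sigma-\rho\ge\theta\}$ has probability at least $\theta$. On $\cE$, both $\sigma$ and $1-\rho$ are at least $\theta$. From~\eqref{eq:harris} and Claim~\ref{cl:rho} we get
\[
\Pr(X\text{ is boosting and }G\nto\bH)\ge\Ex\big[\one_\cE(\sigma^{K^k}-\rho)\big]
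\ge\theta^{K^k+1}-\frac{\Ex[\rho(1-\rho)]}{\theta}\ge2\delta_0
\]
for large $n$, where $\delta_0=\theta^{K^k+1}/3$. Let $W$ be the proportion of $K$-sets that are boosting if $G\nto\bH$, and let $W=0$ otherwise. Then $0\le W\le1$ and $\Ex W\ge2\delta_0$, so $\Pr(W\ge\delta_0)\ge\delta_0$. Since $\binom nK\ge(n/K)^K$, part (b) holds with $\delta=\delta_0K^{-K}$.
\end{proof}

\section{The container lemmas}\label{sec:cont}

Here we prove Lemmas~\ref{lem:sparse} and~\ref{lem:dense}. For a hypergraph $\cH$, let $\Delta_j(\cH)$ be the largest number of hyperedges that contain a given set of $j$ vertices.

\begin{theorem}[Balogh, Morris and Samotij {\cite[Proposition~3.1]{BMS}}]\label{thm:BMS}
For every integer $u\ge2$ and every $D>0$ there is $\zeta>0$ such that the following holds. Let $\tau\in(0,1)$, and let $\cH$ be a non-empty $u$-uniform hypergraph with
\[
\Delta_j(\cH)\le D\tau^{j-1}e(\cH)/v(\cH)\qquad\text{for all }j\in[u].
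\]
Then one can assign to each set $S$ of at most $(u-1)\tau v(\cH)$ vertices a set $g(S)$ of at most $(1-\zeta)v(\cH)$ vertices, so that every independent set of $\cH$ lies in $S\cup g(S)$ for some such $S$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
If $e(F)\le1$, then there is at most one maximal $(F,U)$-free graph, and we let $\cC$ consist of it if it exists. Assume now that $u=e(F)\ge2$, and let $v$ be the number of non-isolated vertices of $F$. Fix $d$ with $\max\{1,m_2(F)\}<d<\mu$, and put $\tau=n^{-1/d}$.

Suppose that a graph $C$ on $[n]$ violates (b). Let $\cH$ be the hypergraph with vertex set $C$ whose hyperedges are the sets $F(t)\se C$ with $t\in U$. A hyperedge arises from at most $v!\,n^{k-v}$ tuples, so $e(\cH)\ge\gamma n^v/v!$. Also $|C|\ge\gamma n^2/2$, because at most $2|C|n^{k-2}$ tuples map a fixed edge of $F$ into $C$. Any $j\ge1$ edges of $F$ span at least $2+(j-1)/d$ vertices, whence
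\[
\Delta_j(\cH)=O\big(n^{v-2}\tau^{j-1}\big)\le D\tau^{j-1}e(\cH)/v(\cH)
\]
for some $D=D(F,\gamma)$. The $(F,U)$-free subgraphs of $C$ are independent in $\cH$. By Theorem~\ref{thm:BMS}, for large $n$ each of them lies in one of $\exp(O(\tau n^2\log n))$ subgraphs of $C$ with at most $(1-\zeta/2)|C|$ edges.

Start from $K_n$, and repeatedly replace each graph that violates (b) by these subgraphs. A graph violating (b) has at least $\gamma n^2/2$ edges, so the process ends after a bounded number of rounds. The final family satisfies (a) and (b), and its size is $\exp(O(n^{2-1/d}\log n))=e^{o(M)}$.
\end{proof}

The proof of Lemma~\ref{lem:dense} replaces the graphs $C_f$ one at a time. It uses a sampling argument of the kind familiar from work on weak regularity, such as~\cite{FrK}.

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
Fix $A$. A single replacement is described by the following claim.

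\begin{claim}\label{cl:step}
Let $f\in E(B)$, $\theta\in(0,1)$ and $w=\lceil\theta^{-4}\rceil$. There is a family $\cR_{f,\theta}$ of at most $(n^k4^n)^w$ graphs with the following property. If $\Lambda_A(\bC)\le\theta^2$, then there is $R\in\cR_{f,\theta}$ such that $|C_f\sm R|\le2\theta n^2$, and such that $\Lambda_A\le2\theta$ after $C_f$ is replaced by $R$.
\end{claim}

\begin{proof}
We may assume that $f=\{1,2\}$. Write the elements of $[n]^k$ as $t=(x,y,z)$, with $z\in[n]^{k-2}$. No other edge of $B$ contains both $1$ and $2$. So the indicator of the event that $t(f')\in C_{f'}$ for all $f'\ne f$ has the form $a_z(x)b_z(y)$, for some functions $a_z,b_z\colon[n]\to\{0,1\}$. Define
\[
g(x,y)=\Ex_z\big[\one_A(x,y,z)\,a_z(x)\,b_z(y)\big],
\]
where all averages are uniform. If $C_f$ is replaced by any graph $R$, then the value of $\Lambda_A$ becomes $\Ex_{x,y}[\one_R(xy)g(x,y)]$.

Choose $z_1,\dots,z_w$ independently and uniformly from $[n]^{k-2}$, and let
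\[
\hat g(x,y)=\frac1w\sum_{i=1}^w\one_A(x,y,z_i)\,a_{z_i}(x)\,b_{z_i}(y).
\]
For fixed $(x,y)$, this has mean $g(x,y)$ and variance at most $1/w\le\theta^4$. We may therefore fix $z_1,\dots,z_w$ so that $\Ex_{x,y}|\hat g-g|\le\theta^2$. Let $R$ consist of the pairs $xy$ for which both $\hat g(x,y)$ and $\hat g(y,x)$ are at most $\theta$. Then $\Ex_{x,y}[\one_R\,g]\le\theta+\theta^2\le2\theta$, and
\[
\theta\,|C_f\sm R|/n^2\le\Ex_{x,y}[\one_{C_f}\,\hat g]\le\Lambda_A(\bC)+\theta^2\le2\theta^2.
\]
Finally, given $A$, the graph $R$ is determined by $z_1,\dots,z_w$ and by $2w$ functions from $[n]$ to $\{0,1\}$. We let $\cR_{f,\theta}$ consist of all the graphs that arise from such data.
\end{proof}

Let $f_1,\dots,f_u$ be the edges of $B$. Put $\gamma_u=\eta$ and $\gamma_{i-1}=(\gamma_i/2)^2$ for $i\in[u]$, and set $\gamma=\gamma_0$ and $\cR=\bigcup_i\cR_{f_i,\gamma_i/2}$. Then $|\cR|\le2^{Ln}$ for some $L=L(B,\eta)$. Given $\bC$ with $\Lambda_A(\bC)\le\gamma$, apply Claim~\ref{cl:step} to $f_1,\dots,f_u$ in turn, with $\theta=\gamma_i/2$ at step $i$. After step $i$ we have $\Lambda_A\le\gamma_i$ and $|C_{f_i}\sm R_{f_i}|\le\gamma_in^2\le\eta n^2$, as required.
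\end{proof}

\section{The probabilistic lemmas}\label{sec:prob}

Both proofs in this section are standard. The first combines Janson's inequality with a well-known thinning argument; see~\cite[Chapter~2]{JLR}.

\begin{proof}[Proof of Lemma~\ref{lem:janson}]
Write $H=H_i$. The graph $Q$ has at least $\beta n^{v(H)}$ cliques of order $v(H)$, and so at least as many copies of $H$. Let $Z$ count those that lie in $G(n,p'/2)$, so that $\Ex Z=\Omega(n^{\lambda(H)})$. Let $\overline\Delta$ be the expected number of ordered pairs of such copies, possibly equal, that share an edge. By~\eqref{eq:lambda},
\[
\overline\Delta=\sum_{J\se H,\ e(J)\ge1}O\big(n^{2\lambda(H)-\lambda(J)}\big)=O\big(n^{2\lambda(H)}/M\big).
\]
Janson's inequality gives $\Pr(Z=0)\le\exp\big(-(\Ex Z)^2/(2\overline\Delta)\big)\le e^{-2\kappa M}$, for some $\kappa>0$ that does not depend on $Q$ or $i$.

Let $\cE$ be the event that some set of at most $\kappa M$ edges meets every copy of $H$ in $Q\cap G(n,p')$. Generate $G(n,p'/2)$ by deleting each edge of $G(n,p')$ independently with probability $1/2$. Given $\cE$, all edges of such a set are deleted with probability at least $2^{-\kappa M}$, and then $Z=0$. Hence $\Pr(\cE)\le2^{\kappa M}e^{-2\kappa M}\le e^{-\kappa M}$.
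\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
Condition (ii) says that each edge of $H_1$ lies in some $J\se H_1$ with $\lambda(J)<2-1/m$. On the other hand, since $m_2(F)\le m$, each $I\se F$ with at least one edge has $\lambda(I)\ge2-1/m$.

Fix $t$. If a copy of $H_1$ in $G\cup F(t)$ uses an edge of $F(t)$, then so does a copy of some such $J$. Let $I$ be the graph formed by the edges of this copy of $J$ that lie in $F(t)$, together with their endpoints. There are $O(1)$ choices for $J$ and $I$. For each of them, the expected number of ways to complete $I$ to a copy of $J$ with edges of $G$ is
\[
O\big(n^{v(J)-v(I)}p^{e(J)-e(I)}\big)=O\big(n^{\lambda(J)-\lambda(I)}\big)=n^{-\Omega(1)}.
\]
So the expected number of exceptional tuples is $n^{k-\Omega(1)}$, and Markov's inequality finishes the proof.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:decomp}}

Part (a) follows from the Deterministic Lemma of Kuperwasser and Samotij~\cite[Section~2]{KS}, which implies the following. If $\cF$ is a family of strictly $2$-balanced graphs of $2$-density at least $m>1$, and every $2$-colouring of $E(B)$ has a monochromatic member of $\cF$, then $m(B)>m$. (A graph is \emph{strictly $2$-balanced} if all its proper subgraphs have smaller $2$-density.) We apply this to the family of all minimal subgraphs of $B$ with $2$-density at least $m$.

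Part (b) was conjectured by Kuperwasser, Samotij and Wigderson~\cite{KSW}, who used matroids to prove it for integer $m$. In~\cite{CMSW} it is proved with a pseudoforest in place of the forest. We understand that the conjecture is settled in the preprint~\cite{Yancey}, which we have not seen. We claim no priority for it, and give a proof so as not to depend on that preprint.

Write $m=d+\zeta$, with $d=\lfloor m\rfloor\ge1$. Let $b$ be the largest integer such that
\[
b<(1-\zeta)(2m+1)\qquad\text{and}\qquad b\le2d-1.
\]
Then $b\ge0$. For a set $E$ of edges, let $v(E)$ be the number of vertices it covers. Call a set of edges \emph{sparse} if each non-empty subset $E$ satisfies $|E|\le d\,v(E)-b$. We use two classical facts; see~\cite[Chapter~13]{Frank}. First, the sparse sets are the independent sets of a matroid, whose rank function $\rho(E)$ is the minimum of $|E_0|+\sum_{i\ge1}(d\,v(E_i)-b)$ over all partitions of $E$ into a set $E_0$ and non-empty sets $E_1,E_2,\dots$. Second, by the matroid union theorem, a ground set splits into two sets that are independent in two given matroids if the size of each subset is at most the sum of its two ranks.

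\begin{claim}
$E(B)$ can be partitioned into a forest $F$ and a sparse set $L$.
\end{claim}

\begin{proof}
Let $E\se E(B)$ be non-empty and put $u=v(E)$. We first check that
\[
(1-1/m)|E|<du-b.
\]
If $u\ge2m+1$, this follows from $|E|\le mu$ and $b<(1-\zeta)u$. If $2\le u\le2m+1$, it holds because $du-b-(1-1/m)u(u-1)/2$ is a concave function of $u$ that is positive at both ends of this interval.

The rank formula now gives $\rho(E)>(1-1/m)|E|$. Thus $|E|-\rho(E)<|E|/m\le u$, and so $|E|\le\rho(E)+u-1$. If $E$ is connected, then $u-1$ is its rank in the graphic matroid. Both ranks are additive over connected components, since $b\ge0$. Hence the matroid union theorem applies.
\end{proof}

Take any such partition. Call a vertex set $U$ \emph{full} if $|U|=2d+1$ and $e_L(U)=d|U|-b$, where $e_L(U)$ counts the edges of $L$ inside $U$.

\begin{claim}\label{cl:full}
If $m_2(L)>m$, then there is a full set, and either $b\le d-2$ or $(d,b)=(1,0)$.
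\end{claim}

\begin{proof}
Let $U$ be a set of $u\ge3$ vertices with $e_L(U)>m(u-2)+1$. Since $\binom u2=\frac{u+1}2(u-2)+1$, we have $u>2m-1$. Since $e_L(U)\le du-b$, we have $b\ne2d-1$, and hence $b+1\ge(1-\zeta)(2m+1)$. Therefore
\begin{equation}\label{eq:viol}
m(u-2)+1<e_L(U)\le du-b\le m(u-2)+\zeta(2m+1-u).
\end{equation}
So $\zeta(2m+1-u)>1$, while $2m+1-u<2$. This forces $\zeta>1/2$ and $2m-1<u<2m$. Thus $u=2d+1$, and then $2\zeta^2>1$. The outer terms of~\eqref{eq:viol} differ by less than $1$, so $U$ is full. Finally, $du-b>m(u-2)+1$ rearranges to $b<(2d-1)(1-\zeta)<(2d-1)/3$. This gives $b=0$ if $d=1$, and $b\le d-2$ if $d\ge2$.
\end{proof}

Choose the partition $(F,L)$ with the fewest full sets. By Claim~\ref{cl:full}, it suffices to show that there is no full set in either of the following two cases; we then take $B_1=L$ and $B_2=F$. Suppose that $U$ is full. For each edge $e\in L$ inside $U$, the graph $F+e$ contains a cycle, since otherwise we could move $e$ to $F$ and have fewer full sets.

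\medskip
\noindent\emph{Case 1: $b\le d-2$.}
For a non-empty vertex set $W$, put $\psi(W)=d|W|-b-e_L(W)\ge0$. This function is submodular on intersecting pairs. If $1\le|W|\le2d$, then
\[
\psi(W)\ge\tfrac12|W|(2d+1-|W|)-b\ge d-b\ge2.
\]
Exactly $b<2d$ pairs in $U$ are missing from $L$, so $L[U]$ is connected and $F[U]$ is not. Choose $e\in L[U]$ joining two components of $F[U]$. The cycle in $F+e$ leaves $U$, so it has an edge $f$ with exactly one end in $U$. Then $F+e-f$ is a forest.

Let $W$ contain both ends of $f$. If $W\supseteq U$, then $W$ contains $e$, so exchanging $e$ and $f$ does not change $\psi(W)$. Otherwise $1\le|W\cap U|\le2d$, and
\[
\psi(W)\ge\psi(W\cap U)+\psi(W\cup U)-\psi(U)\ge2.
\]
Hence $L-e+f$ is sparse and has no new full set. As $U$ is no longer full, this contradicts the choice of $(F,L)$.

\medskip
\noindent\emph{Case 2: $(d,b)=(1,0)$.}
Now a set of edges is sparse if and only if each of its components has at most one cycle, and the full sets are the triangles of $L$. The three vertices of $U$ lie in one tree of $F$. Name them $u,v,w$ so that $u$ is a leaf of the smallest subtree of $F$ containing them. Let $T$ be the component of $u$ in $L-uv-uw$. Then $T$ is a tree avoiding $v$ and $w$, and $uv$ and $uw$ are the only edges of $L$ that leave $T$.

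Let $f=xy$, with $x\in V(T)$, be the first edge leaving $T$ on the path in $F$ from $u$ to $v$. Then $F+uv-f$ is a forest. Also $L-uv+f$ is sparse, because the component of $x$ in $L-uv$ is a tree. By the choice of $(F,L)$, the edge $f$ lies in a triangle of $L-uv+f$. This triangle has a second edge leaving $T$, which must be $uw$. So $x=u$ or $y=w$.

In both cases $f$ also lies on the path in $F$ from $u$ to $w$; when $x=u$, this is because $u$ is a leaf. The same argument then shows that $f$ and $uv$ lie in a common triangle of $L-uw+f$, so $x=u$ or $y=v$. It follows that $x=u$, and that $y$ is adjacent in $L$ to both $v$ and $w$. But then $uvw$ and $yvw$ are two cycles in one component of $L$, a contradiction. \qed

\end{document}
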